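\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Scott correction for large atoms and molecules\\ in a quantized radiation field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bA}{{\bf A}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bM}{{\bf M}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
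\newcommand{\sfs}{\mathsf s}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\TF}{{\rm TF}}
\newcommand{\Vn}{V_{\rm nuc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an error $o(Z^2)$, the ground state energy of a neutral molecule of nuclear charge $Z$ in non-relativistic quantum electrodynamics. The limit is $Z\to\infty$ with $Z\al^2$ fixed, and the ultraviolet cutoff $\Lambda$ may be as large as $Z^{1+\delta}$. The energy is the sum of the Thomas-Fermi energy, a self-energy linear in $\Lambda$, and a Scott term. For $\Lambda\ll Z$ the Scott term is the non-magnetic one. For $\Lambda\sim Z$ it is given by a classical variational problem. Both statements hold for every value of $Z\al^2$. For $\Lambda\gg Z$ and small $Z\al^2$ it is the term found by Erd\H os, Fournais and Solovej for a classical self-generated field.
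\end{abstract}

\noindent{\it Running title:} Scott correction for the quantized field

\section{Introduction and the main result}

We consider $Z$ electrons, $M$ static nuclei, and the quantized electromagnetic field in the Coulomb gauge. The nuclei have charges $Z_m=Zz_m$ and positions $R_m=Z^{-1/3}r_m$. The numbers $z_m>0$, with $\sum_mz_m=1$, and the distinct points $r_m\in\bR^3$ are fixed. For a vector potential $A$ we write
$$
p=-i\nabla,\qquad \Pi_A=p+A,\qquad \cD_A=\sigma\cdot\Pi_A ,
$$
so that $\cD_A^2=\Pi_A^2+\sigma\cdot\curl A$ is the Pauli operator on $L^2(\bR^3;\mathbb C^2)$. We use the units of \cite{ES,EFS3}, in which the only parameter is the fine structure constant $\al$. The quantized vector potential and the field energy are
\begin{align*}
\bA(x)&=\frac{\al^{1/2}}{2\pi}\sum_\pm\int\frac{g(|k|/\Lambda)}{|k|^{1/2}}\,
{\bf e}_\pm(k)\big(c_\pm(k)e^{ikx}+c_\pm(k)^*e^{-ikx}\big)\rd k,\\
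H_f&=\al^{-1}\sum_\pm\int|k|\,c_\pm(k)^*c_\pm(k)\,\rd k .
\end{align*}
Here $c_\pm(k)$ are the photon annihilation operators and ${\bf e}_\pm(k)$ the polarization vectors. The form factor $g$ is a fixed smooth function with $0\le g\le1$, $g=1$ on $[0,\frac12]$ and $g=0$ on $[1,\infty)$. With $\Vn(x)=\sum_mZ_m|x-R_m|^{-1}$, the Pauli-Fierz Hamiltonian is
$$
H=\sum_{j=1}^Z\big[\cD_{\bA}^2-\Vn\big]_j+\sum_{i<j}\frac1{|x_i-x_j|}+H_f .
$$
It acts on the antisymmetric $Z$-electron space tensored with the photon Fock space. The term $\bA^2$ is not normal ordered. Let $E^{\rm qed}$ be the infimum of the spectrum of $H$. Throughout the paper
$$
\kappa:=8\pi Z\al^2\ \text{ is fixed},\qquad \beta:=\frac1{8\pi\al^2}=\frac Z\kappa .
$$

Two quantities enter the result besides the Thomas-Fermi energy $Z^{7/3}E^\TF({\bf z},{\bf r})$ \cite{LS}. The first is the self-energy
$$
\Sigma_\Lambda:=\frac2\pi\,\Lambda\int_0^\infty g(t)^2\rd t .
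$$
The second is a Scott function. Let $B(r)$ be the ball of radius $r$ about the origin. Fix a smooth radial $0\le\phi\le1$, supported in $B(1)$, with $\phi=1$ on $B(1/2)$ and $(1-\phi^2)^{1/2}$ smooth. Put $\phi_R=\phi(\cdot/R)$, $[x]_-=\min\{x,0\}$, and
$$
\cW(\psi,W):=-\frac2{15\pi^2}\int\psi^2W^{5/2},\qquad
\cE_R(A):=\Tr\big[\phi_R(\cD_A^2-|x|^{-1})\phi_R\big]_--\cW(\phi_R,|x|^{-1}).
$$
Let $g_\lambda$ be the Fourier multiplier $g(|k|/\lambda)$, with $g_0=0$ and $g_\infty=1$. Let $\dot H^1$ be the space of vector fields $a\in L^6$ with $\|\nabla a\|^2:=\sum_{i,l}\int|\partial_ia_l|^2<\infty$. For $0\le\lambda<\infty$ define
\begin{equation}\label{Sdef}
2S(\kappa,\lambda):=\inf_{a\in\dot H^1}\Big\{\liminf_{R\to\infty}\cE_R(g_\lambda a)+\kappa^{-1}\|\nabla a\|^2\Big\}.
\end{equation}
For small $\kappa$ let $S(\kappa,\infty):=S(\kappa)$ be the Scott function for a classical self-generated field, defined in \cite[Theorem 2.4]{EFS3}.

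\begin{theorem}\label{thm:main}
There are universal constants $\delta,\kappa_0>0$ with the following property. Fix $\kappa>0$ and let $Z\to\infty$ with
$$
1\le\Lambda\le Z^{1+\delta},\qquad \Lambda/Z\to\lambda\in[0,\infty].
$$
If $\lambda=\infty$, assume $\kappa\le\kappa_0$. Then
\begin{equation}\label{main}
E^{\rm qed}=Z^{7/3}E^\TF({\bf z},{\bf r})+Z\Sigma_\Lambda
+2Z^2\sum_{m=1}^Mz_m^2\,S(\kappa z_m,\lambda/z_m)+o(Z^2).
\end{equation}
The function $S(\kappa,\cdot)$ is finite and continuous on $[0,\infty)$, and $S(\kappa,0)=\frac18$. As $\lambda\to\infty$, it tends to $S(\kappa)$ if $\kappa\le\kappa_0$, and to $-\infty$ if $\kappa$ is large enough.
\end{theorem}

\begin{remark}
The case $\lambda=\infty$ derives the classical model of \cite{EFS3} from the quantum theory: through the Scott term, quantizing the field only adds $\Sigma_\Lambda$ to the energy of each electron. A cutoff at the Compton scale, $\Lambda\sim\al^{-1}$, belongs to the case $\lambda=0$. The last assertion shows that the quantized field does lower the Scott coefficient when $\kappa$ and $\lambda$ are large.
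\end{remark}

\begin{remark}
Second order perturbation theory gives a free electron the energy $\frac2\pi\int_0^\infty g(t/\Lambda)^2\frac{\al t}{1+\al t}\rd t$, see \cite{HS}. This equals $\Sigma_\Lambda+o(Z)$. The term $\bA^2$ alone has vacuum expectation of order $\al\Lambda^2$. For $\Lambda\sim Z$ it would contribute $Z^{5/2}$, which is more than the Thomas-Fermi energy. It is cancelled by the coupling of the spin to the field.
\end{remark}

\begin{remark}
We do not remove the cutoff, and we have not optimized $\delta$. The condition $\kappa\le\kappa_0$ for $\lambda=\infty$ is inherited from \cite{EFS3}. We make no claim about the dependence of $S(\kappa)$ on $\kappa$ in that range.
\end{remark}

Without a field, the leading term of \eqref{main} is due to Lieb and Simon \cite{LS}. The Scott term was established for atoms in \cite{H,SW} and for molecules in \cite{IS}, with another proof in \cite{SS}. For a classical self-generated field and small $\kappa$, Erd\H os and Solovej \cite{ES} obtained the leading term, and Erd\H os, Fournais and Solovej \cite{EFS2,EFS3} obtained the Scott term. Ivrii \cite{Iv} sharpened their remainder. We refer to \cite{FMS} for a survey.

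For the quantized field, the closest earlier result we know is in \cite{ES}. It gives the leading term for small $\kappa$ and $\Lambda\ll Z^{17/24}$. Its proof bounds $H_f$ from below by a classical field energy minus the zero-point energy of the modes inside the atom, as in \cite{BFG}. At $\Lambda=Z$ this loses $Z^{7/2}$, so it cannot reach the momentum scale $Z$ on which the Scott term lives. The self-energy at fixed $\al$ and large $\Lambda$ is a different problem, studied in \cite{LL,Fu}.

Our proof has three main steps.

First, in any state the field can be written as an exact sample of the vacuum plus a classical field, whose energy is at most a certain part $\cI$ of $\la H_f\ra$. No zero-point energy is lost. This is the Gaussian transport inequality, which we prove by F\"ollmer's drift, following Lehec \cite{Le}. A related decomposition is used in Euclidean field theory \cite{BG}.

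Second, the remaining part $\la H_f\ra-\cI$ is at least $Z\Sigma_\Lambda-o(Z^2)$, up to a negligible fraction of the kinetic energy. We show this by completing a square and using a commutator identity, in the spirit of \cite{LYa}.

Third, a typical vacuum sample has an approximate zero mode that is uniformly close to the identity matrix. We construct it like a corrector in homogenization theory. Conjugating by it turns the vacuum field into a relative perturbation of size $Z^{-1/4}$. This still exceeds the relative size $Z^{-1/3}$ of the Scott term. But the perturbation is odd under time reversal, and low energy states are almost even.

Section \ref{sec:tools} states these results, and Section \ref{sec:proof} derives \eqref{main} from them. The longer proofs are in Sections \ref{sec:self}--\ref{sec:scott}.

\section{The quantized field and the one-body estimates}\label{sec:tools}

{\it Convention:} $Z$ is large, and constants $C$ may depend on $g,\kappa,{\bf z},{\bf r},\delta$. We write $X\preceq Y$ if $X\le CZ^{c\delta}Y$ with a numerical constant $c$, and $X=O_*(Y)$ if $|X|\preceq Y$. Thus $\Lambda\preceq Z$ and $\log Z\preceq1$. We take $\delta$ so small that these factors spoil none of the finitely many strict inequalities between exponents below. A density matrix is a trace class operator $0\le\gamma\le1$, and $\varrho_\gamma$ is its density.

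Let $V$ and $\varrho^\TF=V^{3/2}/(3\pi^2)$ be the Thomas-Fermi potential and density of the molecule. Put
$$
d(x)=\min_m|x-R_m|,\qquad f^2=\min\{Z/d,\,d^{-4}\},\qquad
D(\varrho)=\frac12\iint\frac{\varrho(x)\varrho(y)}{|x-y|}\rd x\,\rd y .
$$
By \cite{LS} and \cite[Theorem 7]{SS} we have $0<V\le\Vn\le Z/d$ and $|\partial^nV|\le C_nf^2d^{-|n|}$. Near $R_m$ we have $V=Z_m|x-R_m|^{-1}+O(Z^{4/3})$. Moreover $\int\varrho^\TF=Z$, and
$$
Z^{7/3}E^\TF=\cW-D(\varrho^\TF),\qquad\text{where }\cW:=\cW(1,V).
$$
We abbreviate
$$
H_A:=\cD_A^2-V,\qquad J_A:=\Pi_A^2+Z/d+Z^{4/3},\qquad\theta:=Z^{-2/5}.
$$
Let $0\le\gamma\le2$, $\Tr\gamma\le2Z$ and $\tau=\Tr\gamma\Pi_A^2$. The Lieb-Thirring inequality $\int\varrho_\gamma^{5/3}\le C\tau$ holds for every $A$ \cite{LSe}. With H\"older's inequality it gives
\begin{equation}\label{LT1}
\Tr(\gamma\,Z/d)+\|\varrho_\gamma\|_{6/5}^2\le CZ^{7/6}\tau^{1/2}
\end{equation}
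and, for $0\le W\le Z/d$,
\begin{equation}\label{LT2}
\Tr\gamma J_A\le4\Tr\gamma(\cD_A^2-W)+CZ^{7/3}+C\int|\curl A|^{5/2}.
\end{equation}

\subsection{Vacuum plus classical field}

Let $\mathfrak h$ be the real Hilbert space of divergence free fields in $L^2(\bR^3;\bR^3)$. We realize the Fock space as $L^2$ of the white noise $q$ on $\mathfrak h$. Expectations are denoted by $\bE$, and Fourier multipliers acting on fields are written as functions of $k$. The annihilation operators are the components of the gradient $\nabla_q$. With $\bb:=\al^{-1/2}|k|^{1/2}\nabla_q$ we have
\begin{gather*}
\bA=(2\pi\al)^{1/2}g_\Lambda|k|^{-1/2}q=\bA_-+\bA_-^*,\qquad
\bA_-=\sqrt{2\pi}\,\al\,g_\Lambda|k|^{-1}\bb,\\
\la H_f\ra=\|\bb\Psi\|^2=\int\|\bb(y)\Psi\|^2\rd y .
\end{gather*}
A \emph{vacuum field} $\xi$ is a random field with the law that $\bA$ has under $\bE$. It is smooth, stationary and Gaussian, and its spectral density is at most $C\al|k|^{-1}{\bf 1}(|k|\le\Lambda)$.

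For lower bounds it suffices to take normalized $\Psi$ in a form core. We use polynomials in finitely many coordinates $q(e)$, $\hat e\in C_0^\infty(\bR^3\setminus\{0\})$, whose coefficients are smooth compactly supported electron wave functions. Let $|\Psi|(q)$ be the norm in the electron space, and put
$$
\bv:=\bb\log|\Psi|=|\Psi|^{-2}\re\la\Psi,\bb\Psi\ra_{\rm el},\qquad
\cI:=\bE\big[|\Psi|^2\|\bv\|_2^2\big].
$$
Expanding the square gives
\begin{equation}\label{split}
\la H_f\ra=\cI+\|(\bb-\bv)\Psi\|^2 .
\end{equation}

\begin{lemma}\label{lm:coupling}
On some probability space there are a vacuum field $\xi$ and a random $a\in\dot H^1$ such that $\xi+g_\Lambda a$ has the law of $\bA$ in the state $\Psi$, and $\beta\,\bE\|\nabla a\|^2\le\cI$.
\end{lemma}

\begin{proof}
The polynomial $\varphi=|\Psi|^2$ is a probability density with respect to the Gaussian measure on a finite dimensional subspace of $\mathfrak h$. Let $X_t$ be a Brownian motion in this subspace, and let $\bE'$ be its law weighted by $\varphi(X_1)$. By Girsanov's theorem, $Y_t=X_t-\int_0^tv_s\rd s$ is a Brownian motion under $\bE'$, where
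$$
v_t=\frac{\bE[\nabla\varphi(X_1)\,|\,X_s,\,s\le t]}{\bE[\varphi(X_1)\,|\,X_s,\,s\le t]}
=\bE'[\nabla\log\varphi(X_1)\,|\,X_s,\,s\le t].
$$
By Jensen's inequality, $v=X_1-Y_1$ satisfies
$$
\bE'\big\||k|^{1/2}v\big\|_2^2\le\bE'\big\||k|^{1/2}\nabla\log\varphi(X_1)\big\|_2^2=4\al\cI .
$$
Complete $Y_1$ to a white noise by independent coordinates in the orthogonal complement. Let $\xi$ be the corresponding field and $a=(2\pi\al)^{1/2}|k|^{-1/2}v$. Then $\beta\|\nabla a\|^2=(4\al)^{-1}\||k|^{1/2}v\|_2^2$.
\end{proof}

The second term in \eqref{split} contains the self-energy. The following is proved in Section \ref{sec:self}.

\begin{proposition}\label{prop:self}
Let $T=\sum_j\|(\cD_\bA)_j\Psi\|^2$. Then
$$
\la H_f\ra+\theta T\ge(1-Z^{-1/13})\,\cI+Z\Sigma_\Lambda-CZ^{2-\delta}.
$$
\end{proposition}

\subsection{An approximate zero mode}

Let $G$ be convolution with $\phi(x)/(4\pi|x|)$. Then $-\Delta G=1-G_0$, where $G_0$ is convolution with a function in $C_0^\infty$. In particular the symbol satisfies $|G(k)|\le C\la k\ra^{-2}$. For a vacuum field $\xi$, define the matrix valued functions
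$$
\sfs=\sigma\cdot\xi,\qquad u_1=-G\cD_0\sfs=-\sigma\cdot G\curl\xi,\qquad
u_2=-G\cD_0(\sfs u_1),\qquad U=1+u_1+u_2 .
$$
Then $\cD_0u_1=G_0\sfs-\sfs$, and
\begin{equation}\label{resid}
r:=\cD_\xi U=G_0\sfs+G_0(\sfs u_1)+\sfs u_2 .
\end{equation}
For a Hermitian matrix function $u$ and a potential $W$, let
$$
L_W(u):=\sum_{i,l}\Pi_{A,i}(\sigma_i\sigma_lu+u\sigma_i\sigma_l)\Pi_{A,l}-2Wu .
$$

\begin{lemma}\label{lm:U}
We have $\bE|u_2(x)|^2\preceq Z^{-1}$. There is an even function $0\le\vartheta\le1$ of $\xi$ with $\mathbb P(\vartheta<1)+\la\vartheta,H_f\vartheta\ra\le CZ^{-100}$ such that, whenever $\vartheta>0$, the following holds. On $B(Z^3)$,
\begin{equation}\label{sup}
|\xi|\preceq Z^{3/4},\quad|\nabla\xi|\preceq Z^{7/4},\quad
|u_1|+|G_0\sfs|+|G_0(\sfs u_1)|\preceq Z^{-1/4},\quad|u_2|\preceq Z^{-1/2}.
\end{equation}
For every bounded $A$ and $0\le W\le Z/d$, as forms on functions supported in $B(Z^3)$,
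\begin{equation}\label{dress}
U^*(\cD_{A+\xi}^2-W)U=\cD_A^2-W+L_W(u_1)+\cR,\qquad
\pm L_W(u_1)\preceq Z^{-1/4}J_A,\quad\pm\cR\le\theta J_A .
\end{equation}
\end{lemma}

\begin{proof}
The spectral density of $u_1$ is at most $C\al\la k\ra^{-3}{\bf 1}(|k|\le\Lambda)$. The field $\sfs u_1$ has mean zero, because its mean is the integral of an odd function of $k$. By Wick's theorem its spectral density vanishes for $|k|>2\Lambda$ and is at most
$$
C\al^2\int_{|k-k'|\le\Lambda}\frac{\rd k'}{|k'|\la k-k'\ra^3}\le\frac{C\al^2\log Z}{|k|}.
$$
(Treat $|k'|\le|k|/2$ and $|k'|>|k|/2$ separately.) Hence, for each of the six stationary fields $Y$ in \eqref{sup}, the number $s_Y=(\bE|Y(0)|^2)^{1/2}$ obeys the bound stated there. Put
$$
X=\sum_Y\int\Big|\frac{Y(x)}{Z^\delta s_Y}\Big|^{2n}\la x/Z^3\ra^{-4}\rd x,\qquad\vartheta=\phi(X),
$$
with a fixed integer $n\ge100/\delta$, where $\phi$ is read as a function of the radius. Then $X$ is an even polynomial of degree at most $4n$ in the modes $|k|\le\Lambda$. Equivalence of the moments of Gaussian polynomials gives $\bE X^2\le CZ^{18-4n\delta}$. Also $\la X,H_fX\ra\le4n\Lambda\al^{-1}\bE X^2$. This proves the bounds on $\vartheta$.

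Each $Y$ equals $g_{4\Lambda}Y$. So if $X\le1$, H\"older's inequality gives $|Y|\le C\Lambda^{3/(2n)}Z^\delta s_Y$ on $B(Z^3)$. This is \eqref{sup}. Finally, by the product rule,
$$
\cD_{A+\xi}U\psi=\cD_A\psi+\sum_i\sigma_i(u_1+u_2)\Pi_{A,i}\psi+r\psi ,
$$
and $|r|\preceq Z^{1/4}$ by \eqref{resid}. Expand the square. The largest term in $\cR$ is bounded by $Z^{1/4}\|\Pi_A\psi\|\|\psi\|\le Z^{-5/12}\la\psi,J_A\psi\ra$.
\end{proof}

\subsection{The one-body problems}

Define
\begin{align*}
F(\beta)&:=\inf_{a\in\dot H^1}\big\{\Tr[H_{g_\Lambda a}]_-+\beta\|\nabla a\|^2\big\},\\
\cG(A)&:=\inf_\gamma\Tr\gamma\big[(1-\theta)\cD_A^2-V-\theta Z/d\big].
\end{align*}
The last infimum is over density matrices supported in $B(2)$ with $\Tr\gamma\le Z$. Write $\cS=2\sum_mz_m^2S(\kappa z_m,\lambda/z_m)$. The next two results hold under the hypotheses of Theorem \ref{thm:main}. They are proved in Sections \ref{sec:scott} and \ref{sec:noise}, respectively.

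\begin{proposition}[Classical field]\label{prop:cl}
{\rm(i)} The number $\cS$ is finite, and
$$
\cW-CZ^2\le F(\beta/2)\le F(\beta)\le\cW+CZ^2,\qquad F(\beta)\ge\cW+Z^2\cS-o(Z^2).
$$
{\rm(ii)} Let $\eta>0$. For large $Z$ there are a divergence free $a\in H^1$ and a projection $P$ of rank $Z$, onto $H^1$ functions supported in $B(Z^2)$, such that $A=g_\Lambda a$ satisfies $\Tr PJ_A\le C_\eta Z^{7/3}$ and
$$
\Tr P(\cD_A^2-\Vn)+D(\varrho_P)+\beta\|\nabla a\|^2\le Z^{7/3}E^\TF+Z^2(\cS+\eta).
$$
\end{proposition}

\begin{proposition}[Removal of the vacuum field]\label{prop:noise}
For all $\frac34\beta\le\beta'\le\beta$ and $a\in\dot H^1$,
$$
\cG(\xi+g_\Lambda a)+\beta'\|\nabla a\|^2\ge
\begin{cases}F(\beta')-Z^{2-1/100}&\text{if }\vartheta>0,\\
-CZ^3\big(1+\|\nabla\xi\|_{L^\infty(B(2))}\big)&\text{always}.\end{cases}
$$
\end{proposition}

\section{Proof of the Main Theorem \ref{thm:main}}\label{sec:proof}

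Here we prove \eqref{main}. The properties of $S$ are proved in Section \ref{sec:scott}.

\subsection{Lower bound}

Smear each electron over a sphere of radius $s=Z^{-2/3}$. Newton's theorem and the positivity of $D$ give
$$
\sum_{i<j}\frac1{|x_i-x_j|}\ge\sum_j\Big[\varrho^\TF*|x|^{-1}-\frac{CZ^{1/2}}d\Big](x_j)-D(\varrho^\TF)-\frac Z{2s}.
$$
Here we used
$$
\int_{|y|<s}\frac{\varrho^\TF(x-y)}{|y|}\rd y\le\frac{CZ^{3/2}s^2}{(d+s)^{3/2}}\le\frac{CZ^{1/2}}d .
$$
Set aside the part $\theta T$ of the kinetic energy and apply Proposition \ref{prop:self}. For each field configuration, localize the electrons with $\phi_2$ by the IMS formula. The localization error is at most $CZ$. Outside $B(1)$ we have $V+\theta Z/d\le CZ^{3/5}$, and we drop the kinetic energy there. With $\beta'=(1-Z^{-1/13})\beta$, Lemma \ref{lm:coupling} then gives
\begin{align*}
\la\Psi,H\Psi\ra&\ge\bE\big[|\Psi|^2\cG(\bA)\big]+(1-Z^{-1/13})\cI+Z\Sigma_\Lambda-D(\varrho^\TF)-CZ^{2-\delta}\\
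&\ge\bE\big[\cG(\xi+g_\Lambda a)+\beta'\|\nabla a\|^2\big]+Z\Sigma_\Lambda-D(\varrho^\TF)-CZ^{2-\delta}.
\end{align*}
Apply Proposition \ref{prop:noise}. Sobolev's inequality gives $\bE\|\nabla\xi\|_{L^\infty(B(2))}^2\le CZ^{10}$, so the event $\vartheta=0$ contributes at least $-C$. The last expectation is therefore at least $F(\beta')-o(Z^2)$. Since $F$ is concave, Proposition \ref{prop:cl}(i) gives
$$
F(\beta')\ge F(\beta)-2Z^{-1/13}\big(F(\beta)-F(\beta/2)\big)\ge\cW+Z^2\cS-o(Z^2).
$$
This is the lower bound in \eqref{main}.

\subsection{Upper bound}

Take $a$, $A$ and $P$ from Proposition \ref{prop:cl}(ii), and put $\varrho=\varrho_P$. We may discard the Fourier modes of $a$ above $\Lambda$. By \eqref{LT1}, $D(\varrho)\le C\|\varrho\|_{6/5}^2\le CZ^{7/3}$.

Let $\psi_1,\dots,\psi_Z$ be a basis of the range of $P$. For $\vartheta>0$ let $\Phi_\xi$ be the normalization of $U\psi_1\wedge\dots\wedge U\psi_Z$. Our trial state is $\vartheta\Phi_\xi$, displaced by the Weyl operator that sends $\bA$ to $\bA+A$. Its norm is $1-O(Z^{-100})$. The displacement adds to $H_f$ the constant $\beta\|\nabla a\|^2$ and a term linear in $q$. The latter has expectation zero because $\vartheta$ is even.

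\step{The electronic energy.}
The one-body density matrix of $\Phi_\xi$ is $P_\xi=U\gamma_\xi U^*$, where
$$
\gamma_\xi=P(PU^*UP)^{-1}P=P-2Pu_1P+P\,O_*(Z^{-1/2})P .
$$
Insert this in \eqref{dress}. Up to a term linear in $\xi$,
$$
\Tr P_\xi(\cD_{A+\xi}^2-\Vn)=\Tr P(\cD_A^2-\Vn)+O(\theta Z^{7/3}).
$$
Similarly $\varrho_{P_\xi}=\varrho+\varrho_1+O_*(Z^{-1/2})\varrho$, where $\varrho_1$ is linear in $\xi$ and $|\varrho_1|\preceq Z^{-1/4}\varrho$. The repulsion in a Slater determinant is at most $D(\varrho_{P_\xi})$, which equals $D(\varrho)+O_*(Z^{11/6})$ plus a linear term. The linear terms have expectation zero.

\step{The photon energy.}
Let $(e_n)$ be an orthonormal basis of $\mathfrak h$ consisting of smooth fields, and let $\partial_n=\la e_n,\bb\ra$. Thus $\partial_n\xi=\sqrt{2\pi}\,g_\Lambda e_n$. Since $\Phi_\xi$ is normalized, the remaining photon energy is
$$
\la\vartheta,H_f\vartheta\ra+\bE\,\vartheta^2\sum_n\|\partial_n\Phi_\xi\|^2 .
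$$
With $X_n=(\partial_nU)U^{-1}$ we have $\partial_n\Phi_\xi=\big(\sum_jX_n(x_j)-\re\Tr P_\xi X_n\big)\Phi_\xi$. Hence
\begin{equation}\label{BO}
\|\partial_n\Phi_\xi\|^2=\|(1-P_\xi)X_nP_\xi\|_{\rm HS}^2+(\im\Tr P_\xi X_n)^2 .
\end{equation}

The first term is at most $(1+O_*(Z^{-1/4}))\Tr P(\partial_nU)^*\partial_nU$. At every point $x$,
$$
\sum_n(\partial_nu_1)^2=\frac{4\pi}{(2\pi)^3}\int g(|k|/\Lambda)^2k^2G(k)^2\rd k=\Sigma_\Lambda+O(1).
$$
Since $u_2(x)$ is a two-photon vector, $\bE\sum_n|\partial_nu_2|^2\le2\Lambda\al^{-1}\bE|u_2|^2\preceq Z^{1/2}$. So the first term of \eqref{BO} contributes at most $Z\Sigma_\Lambda+O_*(Z^{7/4})$.

For the second term, write $X_n=\partial_nu_1+(\partial_nu_1)(U^{-1}-1)+(\partial_nu_2)U^{-1}$. The first piece is Hermitian and does not contribute. For any matrix function $\varphi$, Bessel's and Sobolev's inequalities give
\begin{equation}\label{Bessel}
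\sum_n\Big|\int\tr\varphi\,\partial_n\sfs\Big|^2\le C\|\varphi\|_2^2,\qquad
\sum_n\Big|\int\tr\varphi\,\partial_nu_1\Big|^2\le C\|\varphi\|_{\dot H^{-1}}^2\le C\|\varphi\|_{6/5}^2 .
\end{equation}
The second piece therefore contributes $O_*(Z^{-1/2})\|\varrho\|_{6/5}^2$. For the third piece, put $\varphi(x)=U(x)^{-1}P_\xi(x,x)$ and $\Upsilon=i\sum_l(\nabla G\varphi)_l\,\sigma_l$. Then
$$
\Tr P_\xi(\partial_nu_2)U^{-1}=-\int\tr\Upsilon\big[(\partial_n\sfs)u_1+\sfs\,\partial_nu_1\big].
$$
The function $\Upsilon$ is supported in $B(Z^2+1)$, and $|\varphi|\le C\varrho$. The Sobolev, Young and Calder\'on-Zygmund inequalities give
$$
\|\Upsilon\|_2+\|\Upsilon\|_{6/5}+\|\nabla\Upsilon\|_{6/5}\le C\|\varrho\|_{6/5}.
$$
Now write $\sfs=G_0\sfs-\cD_0u_1$ and move the derivative off $u_1$ by the product rule. With \eqref{sup} this yields
$$
\|u_1\Upsilon\|_2+\|\Upsilon\sfs\|_{\dot H^{-1}}\preceq Z^{-1/4}\|\varrho\|_{6/5}.
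$$
By \eqref{Bessel}, the second term of \eqref{BO} contributes $O_*(Z^{11/6})$ in total.

Altogether $E^{\rm qed}\le Z^{7/3}E^\TF+Z\Sigma_\Lambda+Z^2(\cS+\eta)+o(Z^2)$. Since $\eta$ is arbitrary, \eqref{main} follows. \qed

\section{The self-energy}\label{sec:self}

In this section we prove Proposition \ref{prop:self}. Put
$$
\cQ=Z^2+\la H_f\ra+Z^{-1/3}T,\qquad K=Z^{1-\delta},\qquad p_0=Z^{5/6},\qquad\chi={\bf 1}(|p|\le p_0).
$$
Let $h=g_\Lambda(1-g_K)$, which is supported in $K/2\le|k|\le\Lambda$. Let $\varphi$ be the convolution kernel of $\sqrt{2\pi}\,h|k|^{-2}$. A dyadic decomposition gives $\|\nabla\varphi\|_1\le C/K$. The numbers
$$
\Sigma'=2\int|\nabla\varphi|^2=\frac2\pi\int_0^\infty h^2\,\rd|k|,\qquad
\Sigma''=\frac2\pi\int_0^\infty hg_\Lambda\,\rd|k|
$$
are both $\Sigma_\Lambda+O(K)$. Define
$$
\bM=\varphi*\bb,\qquad Y(y)=-\sum_j\sigma_j\times\nabla\varphi(x_j-y)\,\chi_j .
$$
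In scalar products we include the integration over $y$. By \eqref{split},
\begin{equation}\label{sq}
\la H_f\ra-\cI\ge2\re\la Y\Psi,\bb\Psi\ra-2\re\la Y\Psi,\bv\Psi\ra-\|Y\Psi\|^2 .
\end{equation}

\step{Step 1: Bounds from the Pauli principle.}
Let $w(k)$ be a multiplier. Let $v(p)$ satisfy $|v|\le1$ and vanish for $|p|>s$. Then
\begin{equation}\label{Pauli}
\sum_j\|(w\bb)(x_j)v(p_j)\Psi\|^2\le C\min\big\{s^3\|w\|_\infty^2,\ Z\|w\|_2^2\big\}\la H_f\ra .
\end{equation}
For the first bound, note that the positive one-body operator $v^*\delta_xv$ has trace at most $Cs^3$. On fermions, its sum over the particles is therefore at most $Cs^3$. Then use $\int\|(w\bb)(x)\Psi\|^2\rd x\le\|w\|_\infty^2\la H_f\ra$. The second bound is the Schwarz inequality for each $j$.

Split $\bA_-$ at $|k|=sZ^{-1/3}$. Use the second bound for the low modes and the first for the high modes. This gives
\begin{equation}\label{Aminus}
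\sum_j\|\bA_-(x_j)v(p_j)\Psi\|^2\le CsZ^{-1/3}\la H_f\ra .
\end{equation}
The commutation relations give $\|\bA(x)\Phi\|^2\le4\|\bA_-(x)\Phi\|^2+C\al\Lambda^2\|\Phi\|^2$. Hence
\begin{equation}\label{Pichi}
\sum_j\|(\Pi_\bA\chi)_j\Psi\|^2\preceq Z^{8/3}+Z^{1/2}\la H_f\ra\le Z^{2/3}\cQ .
\end{equation}
Let $\tilde\chi={\bf 1}(|p|\le p_0+2\Lambda)$. The first bound in \eqref{Pauli}, and $|[\bM_i(x),\bM_l(x)^*]|\preceq\al^{-1}$, give
\begin{equation}\label{Mb}
\sum_j\|\bM(x_j)\tilde\chi_j\Psi\|^2\preceq Z^{-1}\cQ,\qquad
\sum_j\|\bM(x_j)^*\chi_j\Psi\|^2\preceq Z^{-1/2}\cQ .
\end{equation}

\step{Step 2: The last two terms of \eqref{sq}.}
The diagonal terms in $\|Y\Psi\|^2$ sum to at most $Z\Sigma'$. The others are bounded by
$$
C\sum_{l\ne j}\la\chi_j\Psi,(|\nabla\varphi|*|\nabla\varphi|)(x_j-x_l)\chi_j\Psi\ra
\le CZp_0^3\|\nabla\varphi\|_1^2\preceq Z^{3/2}.
$$
Here we fixed $x_l$ and used the Pauli principle in the other variables.

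For fixed $q$, let $\gamma$ be the one-body density matrix of $\Psi/|\Psi|$. Then $|\Psi|^{-2}\la\Psi,Y(\cdot)\Psi\ra_{\rm el}$ is a convolution of $\nabla\varphi$ with $(\chi\gamma)(x,x)$. Moreover $|(\chi\gamma)(x,x)|^2\le Cp_0^3\varrho_\gamma(x)$. Therefore
$$
|\la Y\Psi,\bv\Psi\ra|\le C\|\nabla\varphi\|_1(p_0^3Z)^{1/2}\cI^{1/2}\preceq Z^{-1/4}\cQ .
$$

\step{Step 3: The main term.}
We have $\la Y\Psi,\bb\Psi\ra=-\sum_j\la\chi_j\Psi,\sigma_j\cdot\curl\bM(x_j)\Psi\ra$. The field $\bM$ is divergence free, and $[\bM_i(x),\bA_l(x)]=\frac13\delta_{il}\Sigma''$. Commuting $\bM$ through $\cD_\bA$ therefore gives
$$
-\sigma\cdot\curl\bM=\Sigma''+\sum_{i,l}\sigma_i\sigma_l\Pi_{\bA,l}\bM_i-(\sigma\cdot\bM)\cD_\bA .
$$
In the second term we may insert $\tilde\chi$ on the right, because each field changes the electron momentum by at most $\Lambda$. By \eqref{Pichi} and \eqref{Mb} this term contributes $O_*(Z^{-1/6}\cQ)$. By \eqref{Mb} and $T\le Z^{1/3}\cQ$, the third term contributes $O_*(Z^{-1/12}\cQ)$. With $n=\sum_j\|(1-\chi_j)\Psi\|^2$ we obtain
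$$
\re\la Y\Psi,\bb\Psi\ra=(Z-n)\Sigma''+O_*(Z^{-1/12}\cQ).
$$

\step{Step 4: The number of fast electrons.}
Let $v=\cD_0^{-1}(1-\chi)$, so that $1-\chi=(\cD_\bA-\sigma\cdot\bA)v$. Decompose $v$ dyadically in $|p|$ and use \eqref{Aminus} on each piece. This gives
$$
\sum_j\|\bA(x_j)v_j\Psi\|^2\le C\frac{Z\al\Lambda^2}{p_0^2}+C\frac{Z^{-1/3}}{p_0}\la H_f\ra\preceq Z^{-7/6}\cQ .
$$
Hence $n\preceq(ZT)^{1/2}/p_0+Z^{1/2}(Z^{-7/6}\cQ)^{1/2}\preceq Z^{-1/12}\cQ^{1/2}$. Since $\Sigma''\preceq Z\le\cQ^{1/2}$, we get $n\Sigma''\preceq Z^{-1/12}\cQ$.

Inserting these bounds in \eqref{sq},
$$
\la H_f\ra-\cI\ge Z\Sigma_\Lambda-CZK-Z^{-1/13}\cQ .
$$
Move $Z^{-1/13}\la H_f\ra$ to the left and divide by $1+Z^{-1/13}$. Since $\frac13+\frac1{13}>\frac25$, Proposition \ref{prop:self} follows. \qed

\section{Semiclassics in the vacuum field}\label{sec:noise}

In this section we prove Proposition \ref{prop:noise}. We first show that perturbations which are odd under time reversal have small expectation in low energy states. Put $\Delta=Z^{103/48}$, so that $(\Delta Z^{7/3})^{1/2}=Z^{215/96}$.

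\begin{lemma}\label{lm:odd}
Let $A$ be bounded, with $\|\nabla A\|^2\preceq Z^{13/12}$ and $\int|\curl A|^{5/2}\preceq\Delta$. Let $\gamma$ be a density matrix with $\Tr\gamma J_A\preceq Z^{7/3}$ and $\Tr\gamma H_A-\cW\preceq\Delta$. Then, for every bounded, Hermitian, traceless matrix function $u$,
$$
|\Tr u[H_A]_-|+|\Tr\gamma L_V(u)|\preceq\|u\|_\infty Z^{215/96}.
$$
\end{lemma}

\begin{proof}
Assume $\|u\|_\infty=1$.

\step{Step 1: Comparison with a Fermi gas.}
As in \cite{ES}, we sort small regions by their field energy. The function $\ell=Z^{-5/16}(d+Z^{-3/4})^{3/4}$ has Lipschitz constant at most $Z^{-1/8}$. So there is a partition of unity $\sum\eta_\nu^2=1$, subordinate to balls $B_\nu$ of bounded overlap with centres $x_\nu$ and radii $\ell_\nu=\ell(x_\nu)$, such that $|\nabla\eta_\nu|\le C/\ell_\nu$. Put $f_\nu=f(x_\nu)$, $b_\nu=\int_{B_\nu}|\nabla A|^2$ and $\e=Z^{-3/16}$. Call $B_\nu$ \emph{regular} if
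$$
Z^{-3/4}\le d(x_\nu)\le Z^{-1/4}\qquad\text{and}\qquad b_\nu\le\e f_\nu^2\ell_\nu .
$$
In this range of $d$ we have $\ell_\nu^{-2}\le Cf_\nu^2$ and $f_\nu^3\ell_\nu^2\le CZ^{7/8}$.

Label the regular balls by $\nu\ge1$, and let $\eta_0^2$ be the sum of all the other $\eta_\nu^2$. The localization error $I=\sum_{\nu\ge0}|\nabla\eta_\nu|^2$ is supported in the regular balls, where $I\le C\ell^{-2}\le Cf^2$. The IMS formula reads
$$
H_A=I+\sum_{\nu\ge0}\eta_\nu(H_A-2I)\eta_\nu .
$$

For $\nu=0$ we use $\cD_A^2\ge\Pi_A^2-|\curl A|$ and the Lieb-Thirring inequality. This gives
$$
\eta_0(H_A-2I)\eta_0\ge\eta_0(\tfrac12\Pi_A^2+V)\eta_0-\cR_0,\qquad
\Tr\cR_0\le C\int|\curl A|^{5/2}+C\int_{\supp\eta_0}f^5,
$$
with $\cR_0\ge0$. The regions $d\le2Z^{-3/4}$ and $d\ge\frac12Z^{-1/4}$ contribute $O(Z^{17/8})$ to the last integral. Any other non-regular ball contributes $Cf_\nu^5\ell_\nu^3\le C\e^{-1}Z^{7/8}b_\nu$.

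For $\nu\ge1$ let $\bar A_\nu$ be the mean of $A$ over $B_\nu$, and put
$$
p_\nu=p+\bar A_\nu,\qquad a_\nu=(A-\bar A_\nu){\bf 1}_{B_\nu},\qquad\mu_\nu=\sup_{B_\nu}(V+2I).
$$
The Poincar\'e-Sobolev inequality gives $\int|a_\nu|^2\le C\ell_\nu^2b_\nu$ and $\int|a_\nu|^5\le C\ell_\nu^{1/2}b_\nu^{5/2}$. Let $\chi_\nu={\bf 1}(|p_\nu|\le C_0f_\nu)$, $\chi_\nu^\perp=1-\chi_\nu$, and
$$
t_\nu=(1-\e)p_\nu^2-\mu_\nu-\tfrac14p_\nu^2\chi_\nu^\perp .
$$
We fix $C_0\ge2$ so large that $t_\nu\ge\frac12p_\nu^2$ on the range of $\chi_\nu^\perp$. On functions supported in $B_\nu$, the Schwarz inequality gives $\cD_A^2\ge(1-\e)p_\nu^2+|a_\nu|^2-\e^{-1}|a_\nu|^2$. Therefore
$$
H_A-2I\ge t_\nu+|a_\nu|^2-2\e^{-1}\chi_\nu|a_\nu|^2\chi_\nu
+\chi_\nu^\perp\big(\tfrac14p_\nu^2-2\e^{-1}|a_\nu|^2\big)\chi_\nu^\perp
$$
on such functions. By the Lieb-Thirring inequality and regularity, the last two terms are bounded below by $-\cR_\nu$, where $\cR_\nu\ge0$ and
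$$
\Tr\cR_\nu\le C\e^{-1}f_\nu^3\ell_\nu^2b_\nu+C\e^{-5/2}\ell_\nu^{1/2}b_\nu^{5/2}\le C\e^{-1}Z^{7/8}b_\nu .
$$

Write $t_\nu=t_\nu^+-t_\nu^-$ with $t_\nu^\pm=\max\{\pm t_\nu,0\}$. Put $\cK=\sum_{\nu\ge1}\eta_\nu t_\nu^-\eta_\nu$ and $\cR=\cR_0+\sum_{\nu\ge1}\eta_\nu\cR_\nu\eta_\nu$. We have shown
\begin{equation}\label{coerc}
H_A+\cK+\cR\ge I+\eta_0(\tfrac12\Pi_A^2+V)\eta_0+\sum_{\nu\ge1}\eta_\nu(t_\nu^++|a_\nu|^2)\eta_\nu\ge0 .
\end{equation}
Since $\e^{-1}Z^{7/8}Z^{13/12}=\Delta$, we have $\Tr\cR\preceq\Delta$. On $B_\nu$ we have $\mu_\nu\le V+Cf^2\ell/d+C\ell^{-2}$. Integrating over the regular balls, we find
\begin{align*}
\Tr\cK&=\frac2{15\pi^2(1-\e)^{3/2}}\sum_{\nu\ge1}\mu_\nu^{5/2}\int\eta_\nu^2
\le|\cW|+C\e Z^{7/3}+C\int\big(f^5\ell/d+f^3\ell^{-2}\big)\\
&\le|\cW|+C\big(\Delta+Z^{101/48}+Z^{17/8}\log Z\big)\le|\cW|+C\Delta .
\end{align*}
Consequently
\begin{equation}\label{gap}
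\Tr\gamma(H_A+\cK+\cR)+\Tr(1-\gamma)\cK\le\Tr\gamma H_A+\Tr\cK+\Tr\cR\preceq\Delta .
\end{equation}

\step{Step 2: The term $\Tr u[H_A]_-$.}
The projection $P={\bf 1}(H_A<0)$ has energy no larger than $\gamma$, so it also satisfies \eqref{gap}. Write
$$
[H_A]_-+\cK=P(H_A+\cK+\cR)P-P\cR P+(\cK-P\cK P).
$$
The first two terms have trace norm $O_*(\Delta)$. The third has trace norm at most $2\big(\Tr(1-P)\cK\big)^{1/2}(\Tr\cK)^{1/2}\preceq Z^{215/96}$. Finally $\Tr u\cK=0$, since $\cK$ does not act on the spin.

\step{Step 3: Reduction of $\Tr\gamma L_V(u)$ to low momenta.}
Let $w_{il}=\sigma_i\sigma_lu+u\sigma_i\sigma_l$, and insert $1=\sum\eta_\nu^2$ next to $w_{il}$ and next to $Vu$. By \eqref{coerc} and \eqref{gap}, the term $\nu=0$ is $O_*(\Delta)$.

For $\nu\ge1$, replace $\eta_\nu\Pi_A$ by $p_\nu\chi_\nu\eta_\nu$. In the potential term, replace $\eta_\nu$ by $\chi_\nu\eta_\nu$. We have
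$$
\eta_\nu\Pi_A-p_\nu\chi_\nu\eta_\nu=i\nabla\eta_\nu+a_\nu\eta_\nu+p_\nu\chi_\nu^\perp\eta_\nu,\qquad
(p_\nu^2+f_\nu^2)\chi_\nu^\perp\le Ct_\nu^+ .
$$
So the squares of the errors, summed over $\nu$, are bounded by a multiple of the right side of \eqref{coerc}. The Schwarz inequality and $\Tr\gamma J_A\preceq Z^{7/3}$ give
$$
\Tr\gamma L_V(u)=\sum_{\nu\ge1}\Tr\Gamma_\nu L_\nu+O_*(Z^{215/96}),
$$
where $\Gamma_\nu=\eta_\nu\gamma\eta_\nu$ and
$$
L_\nu=\chi_\nu\Big(\sum_{i,l}p_{\nu,i}w_{il}p_{\nu,l}-2V{\bf 1}_{B_\nu}u\Big)\chi_\nu,\qquad\|L_\nu\|\le Cf_\nu^2 .
$$

\step{Step 4: Time reversal.}
Fix $\nu\ge1$ and gauge away the constant $\bar A_\nu$. Time reversal sends $p$ to $-p$ and $\sigma$ to $-\sigma$. It therefore changes the sign of $L_\nu$, and it leaves $\eta_\nu$ and all real functions of $p^2$ invariant. Put
$$
\Delta_\nu=\Tr t_\nu^+\Gamma_\nu+\Tr t_\nu^-(\eta_\nu^2-\Gamma_\nu).
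$$
By \eqref{coerc} and \eqref{gap}, $\sum_\nu\Delta_\nu\preceq\Delta$.

Split $\chi_\nu$ into $O(\log Z)$ spectral projections $Q_i$ of $p^2$. On $Q_0$ we have $|t_\nu|\le\tau_0:=f_\nu^2/Z$. On every other $Q_i$, the function $t_\nu$ has a fixed sign and $\tau_i/2<|t_\nu|\le\tau_i$, with $\tau_0<\tau_i\le Cf_\nu^2$. Computing volumes in momentum space gives $\Tr Q_i\eta_\nu^2\le Cf_\nu\ell_\nu^3\tau_i$.

Consider $\Tr(Q_i\Gamma_\nu Q_j+Q_j\Gamma_\nu Q_i)L_\nu$ with $\tau_i\ge\tau_j$ and $i\ne0$. If $t_\nu>0$ on $Q_i$, we use $0\le\Gamma_\nu\le\eta_\nu^2$ to get the trace norm bound
$$
\|Q_i\Gamma_\nu Q_j\|_1\le(\Tr Q_i\Gamma_\nu)^{1/2}(\Tr Q_j\eta_\nu^2)^{1/2}\le C(\Delta_\nu f_\nu\ell_\nu^3)^{1/2}.
$$
If $t_\nu<0$ on $Q_i$, the same bound holds with $\eta_\nu^2-\Gamma_\nu$ in place of $\Gamma_\nu$. This suffices, because $\Tr(Q_i\eta_\nu^2Q_j+Q_j\eta_\nu^2Q_i)L_\nu=0$ by time reversal. The block $i=j=0$ contributes at most $Cf_\nu^5\ell_\nu^3/Z$. Thus
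$$
|\Tr\Gamma_\nu L_\nu|\preceq(\Delta_\nu f_\nu^5\ell_\nu^3)^{1/2}+f_\nu^5\ell_\nu^3/Z .
$$
Sum over $\nu$ and use $\sum f_\nu^5\ell_\nu^3\le CZ^{7/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noise}]
Put $A=g_\Lambda a$ and $b=\|\nabla a\|^2$. Since $A$ is band limited,
\begin{equation}\label{Bern}
\|\curl A\|_\infty\le C\Lambda^{3/2}b^{1/2},\qquad\int|\curl A|^{5/2}\preceq Z^{3/4}b^{5/4}.
\end{equation}
For any $A'$ and $0<t\le\frac12$ we have $(1-\theta)\cD_{A'}^2\ge t(\Pi_{A'}^2-|\curl A'|)$. By \eqref{LT1},
$$
\cG(A')\ge-CZ^{7/3}/t-tZ\|\curl A'\|_{L^\infty(B(2))}.
$$
Optimizing in $t$ gives
\begin{equation}\label{crude}
\cG(\xi+A)+\beta'b\ge\beta'b-CZ^{7/3}-CZ^{5/3}\big(\|\nabla\xi\|_{L^\infty(B(2))}^{1/2}+\Lambda^{3/4}b^{1/4}\big).
\end{equation}
Minimizing over $b$ proves the second bound of the proposition.

Now let $\vartheta>0$. Let $\gamma$ be admissible for $\cG(\xi+A)$, and let $\mathsf E$ be its energy plus $\beta'b$. We may assume $\mathsf E\le F(\beta')\le\cW+CZ^2<0$. Then \eqref{crude} and \eqref{sup} give $b\preceq Z^{17/9}$.

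Put $\gamma'=U^{-1}\gamma(U^*)^{-1}$ and $u=u_1{\bf 1}_{B(2)}$. By \eqref{sup} and \eqref{dress},
\begin{gather}
0\le\gamma'\le1-2u+O_*(Z^{-1/2})\le t,\qquad\text{with a number }t=1+O_*(Z^{-1/4}),\ t\ge1,\label{gp}\\
\mathsf E\ge\Tr\gamma'H_A+\Tr\gamma'L_V(u)+\beta'b-C\theta\Tr\gamma'J_A .\label{Ep}
\end{gather}
In particular $\Tr\gamma'H_A\preceq Z^{-1/4}\Tr\gamma'J_A$. So \eqref{LT2} and \eqref{Bern} give
$$
\Tr\gamma'J_A\preceq Z^{7/3}+Z^{3/4}b^{5/4}.
$$
By Proposition \ref{prop:cl}(i) we have $\Tr\gamma'H_A\ge t\Tr[H_A]_-\ge t(\cW-CZ^2-\frac12\beta b)$. Inserting both bounds in \eqref{Ep},
$$
Zb\preceq Z^{25/12}+Z^{1/2}b^{5/4}\preceq Z^{25/12}+Z^{35/36}b .
$$
Hence $b\preceq Z^{13/12}$. It follows that
$$
\int|\curl A|^{5/2}\preceq Z^{101/48},\qquad\Tr\gamma'J_A+|\Tr[H_A]_-|\preceq Z^{7/3},\qquad
\Tr\gamma'H_A-\cW\preceq Z^{25/12}.
$$
Thus Lemma \ref{lm:odd} applies to $\gamma'/t$. By \eqref{gp},
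$$
\Tr\gamma'H_A\ge\Tr\gamma'[H_A]_-\ge\Tr[H_A]_--2\Tr u[H_A]_--O_*(Z^{11/6}).
$$
Since $\|u\|_\infty\preceq Z^{-1/4}$, the lemma bounds the two terms containing $u$ by $O_*(Z^{191/96})$. So \eqref{Ep} gives
$$
\mathsf E\ge\Tr[H_A]_-+\beta'b-O_*(Z^{191/96})\ge F(\beta')-Z^{2-1/100}.\qedhere
$$
\end{proof}

\section{The Scott term with a cutoff}\label{sec:scott}

It remains to prove Proposition \ref{prop:cl} and the properties of $S$. This section concerns classical fields only. It adapts the multiscale argument of \cite{IS,SS,EFS3}.

We first state the known results that we use, rescaled to our units. Let $\psi$ be real, smooth and supported in a ball of radius $\ell$. Let $W\ge0$ on that ball. Assume $|\partial^n\psi|\le C_n\ell^{-|n|}$ and $|\partial^nW|\le C_nf_0^2\ell^{-|n|}$ for all $n$, with a constant $f_0\ge c/\ell$. Put
$$
\cT(A)=\Tr[\psi(\cD_A^2-W)\psi]_--\cW(\psi,W),
$$
and let $b$ be the integral of $|\nabla A|^2$ over the concentric ball of radius $2\ell$.

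\begin{itemize}
\item[(a)] \cite[Theorem 3.1]{EFS2}. There is a universal $\e_0\in(0,1]$ such that, for every $\e>0$,
$$\cT(A)\ge-\e f_0^2\ell\,b-C_\e f_0^2(f_0\ell)^{2-\e_0}.$$
\item[(b)] \cite[Theorem 3.2]{EFS2}. If $b\le Cf_0^4\ell^3$, then $\cT(A)\le Cf_0^3\ell^{3/2}b^{1/2}+Cf_0^3\ell$.
\item[(c)] \cite[Corollary 15]{SS}. There is a density matrix $\gamma$ with
$$\Tr\gamma\psi(p^2-W)\psi\le\cW(\psi,W)+Cf_0^2(f_0\ell)^{9/5}.$$
The difference $\varrho'=\varrho_\gamma-W^{3/2}/(3\pi^2)$ satisfies $|\varrho'|\le Cf_0^3(f_0\ell)^{-9/10}$ on the ball, and $|\int\psi^2\varrho'|\le C(f_0\ell)^{9/5}$.
\item[(d)] \cite[Theorems 2.4 and 2.7]{EFS3}. There is a universal $\kappa_1>0$ such that, for $\kappa\le\kappa_1$,
$$\inf_A\big\{\Tr[H_A]_-+\beta\|\nabla A\|^2\big\}=\cW+2Z^2\sum_mz_m^2S(\kappa z_m)+o(Z^2).$$
There are $A_R\in H^1$, supported in $B(R/4)$, with $\cE_R(A_R)+\kappa^{-1}\|\nabla A_R\|^2\to2S(\kappa)$ as $R\to\infty$. Without a field, $\cE_R(0)\to\frac14$ and $\Tr[H_0]_-=\cW+O(Z^2)$.
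\end{itemize}

We set $\kappa_0=\kappa_1/2$. By (d), $S(\kappa,0)=\frac18$ and $F(\beta)\le\cW+CZ^2$.

For fixed $R\ge1$ we use a smooth partition of unity
$$
1=\sum_m\phi_m^2+\sum_\nu\psi_\nu^2+\psi_\infty^2,\qquad\phi_m(x)=\phi_R(Z_m(x-R_m)).
$$
Here $\psi_\infty$ is supported in $d\ge1$. The $\psi_\nu$ are supported in $cR/Z\le d\le2$, in balls of radius $\ell_\nu$ comparable to $d/100$ whose doubles have bounded overlap. They satisfy $|\partial^n\psi_\nu|\le C_n\ell_\nu^{-|n|}$. Let $f_\nu$ be the value of $f$ at the centre. Then $f_\nu\ell_\nu\ge c$ and $f_\nu^2\ell_\nu\le CZ$. Summing over dyadic scales gives, for $0<s\le1$ and large $Z$,
\begin{equation}\label{dyad}
\sum_\nu f_\nu^2(f_\nu\ell_\nu)^{2-s}\le C_sZ^2R^{-s/2}.
\end{equation}

\step{Step 1: Lower bound.}
If $\lambda=\infty$, then Proposition \ref{prop:cl}(i) follows from (d) and $\|\nabla g_\Lambda a\|\le\|\nabla a\|$. Let $\lambda<\infty$.

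Localize by the IMS formula. On the $\nu$-th ball apply (a) with $W=V+C\ell_\nu^{-2}$. This $W$ changes the Weyl term by $O(f_\nu^3\ell_\nu)$. On the support of $\psi_\infty$ use the inequality of \cite{LLS},
$$
\Tr[\cD_A^2-W]_-\ge-C\int W^{5/2}-C\|\curl A\|_2^{3/2}\|W\|_4 .
$$
By \eqref{dyad} we obtain, for every $\e>0$ and large $Z$,
\begin{equation}\label{multi}
\Tr[H_A]_-\ge\cW+\sum_m\cT_m(A)-\e Z\|\nabla A\|^2-C_\e Z^2R^{-\e_0/2},
\end{equation}
where
$$
\cT_m(A):=\Tr[\phi_m(H_A-CZ^2R^{-2})\phi_m]_--\cW(\phi_m,V).
$$

Take first $R=1$ and $A=g_\Lambda a$. By \eqref{Bern}, $y:=Z^{-2}\|\curl A\|_\infty\le C(\|\nabla a\|^2/Z)^{1/2}$. Use $\cD_A^2\ge(1+y)^{-1}(\Pi_A^2-Z^2y)$ and the Lieb-Thirring inequality. This gives $\cT_m(A)\ge-CZ^2(1+y)^{3/2}$, which grows sublinearly in $\|\nabla a\|^2$. Hence $F(\beta/2)\ge\cW-CZ^2$, and near-minimizers $a$ of $F(\beta)$ satisfy $\|\nabla a\|^2\le CZ$.

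For such $a$, the fields $Z_m^{-1}a(R_m+\cdot/Z_m)$ are bounded in $\dot H^1$. Pass to a subsequence on which they converge weakly to $a_m$. Since $Z|R_m-R_{m'}|\to\infty$ for $m\ne m'$,
$$
\liminf Z^{-2}\beta\|\nabla a\|^2\ge\sum_mz_m^2(\kappa z_m)^{-1}\|\nabla a_m\|^2 .
$$
The rescaled fields $g_\Lambda a$ converge locally uniformly to $g_{\lambda/z_m}a_m$. The rescaled potential differs from $|x|^{-1}$ by $o(1)$, uniformly on $B(R)$. The localized trace is continuous under this convergence, by concavity and the inequality
\begin{equation}\label{Schwarz}
\cD_{A'}^2\ge(1-t)\cD_A^2-t^{-1}|A-A'|^2,\qquad0<t<1 .
\end{equation}
By the Cwikel-Lieb-Rozenblum bound, the limiting operator has at most
$$
C\int_{B(R)}\big(|x|^{-1}+|\curl g_{\lambda/z_m}a_m|+R^{-2}\big)^{3/2}\le CR^{3/2}
$$
negative eigenvalues. So removing the term $CR^{-2}$ costs at most $CR^{-1/2}$. Thus \eqref{multi} gives
$$
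\liminf\frac{F(\beta)-\cW}{Z^2}\ge\sum_mz_m^2\Big[\cE_R(g_{\lambda/z_m}a_m)+\frac{\|\nabla a_m\|^2}{\kappa z_m}\Big]-C\e-C_\e R^{-\e_0/2}.
$$
Let $R\to\infty$ and then $\e\to0$. This proves part (i), apart from the finiteness of $\cS$, which is shown in Step 3.

\step{Step 2: Compactly supported fields.}
Let $R'\ge2R\ge2$ and $\int_{|x|\ge R/3}|\nabla A|^2\le1$. Cover $R/2\le|x|\le R'$ by balls of radius $\ell\approx|x|/100$, with a subordinate partition of unity. Glue the optimal density matrices for these balls to the one for $\cE_R(A)$. By (b), with $f_0^2=1/\ell$,
\begin{equation}\label{shell}
\cE_{R'}(A)\le\cE_R(A)+CR^{-1/2}+C\sum_{j\ge0}\|\nabla A\|_{L^2(2^jR/3\le|x|\le2^{j+1}R/3)}.
\end{equation}
We claim that for every real $s>2S(\kappa,\lambda)$ there is a compactly supported $a\in H^1$ with
\begin{equation}\label{cpt}
\limsup_{R'\to\infty}\cE_{R'}(g_\lambda a)+\kappa^{-1}\|\nabla a\|^2<s .
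\end{equation}
For $\lambda=0$ take $a=0$. For $\lambda=\infty$, take $A_R$ from (d) with $R$ large and apply \eqref{shell}. In this case $a$ can be taken smooth, since $\cE_R$ is upper semicontinuous on $H^1$.

For $0<\lambda<\infty$, take $a'$ for which the expression in \eqref{Sdef} is below $s$. Let $R\to\infty$ along a sequence realizing the lower limit, and put $a_R=\phi_{4R}a'$. Then $a_R\to a'$ in $\dot H^1$ by Hardy's inequality. The kernel of $g_\lambda$ is a Schwartz function, so $g_\lambda(a_R-a')=O(R^{-n})$ on $B(R)$ for every $n$. The optimal state for $\cE_R(g_\lambda a')$ has particle number and kinetic energy bounded by a power of $R$. Hence the Schwarz inequality gives $\cE_R(g_\lambda a_R)\le\cE_R(g_\lambda a')+o(1)$.

Moreover, the $L^2$ norm of $\nabla g_\lambda a_R$ on $|x|\ge R/3$ tends to zero, and $|\nabla g_\lambda a_R|\le C_n|x|^{-n}$ for $|x|\ge8R$. So the sum in \eqref{shell} tends to zero, and \eqref{cpt} holds with $a=a_R$ for large $R$.

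\step{Step 3: The trial state.}
Choose real numbers $s_m>2S(\kappa z_m,\lambda/z_m)$ and corresponding fields $a_m$ as in \eqref{cpt}. Put
$$
a=\sum_mZ_ma_m(Z_m(\cdot-R_m)),\qquad A=g_\Lambda a .
$$
Then $|A|+Z^{-1}|\nabla A|\le C_nZ(1+Zd)^{-n}$ for every $n$. After rescaling about $R_m$, the field $A$ converges locally uniformly to $g_{\lambda/z_m}a_m$.

Fix a large $R$ and let
$$
\gamma=\sum_m\phi_m\gamma_m\phi_m+\sum_\nu\psi_\nu\gamma_\nu\psi_\nu .
$$
Here $\gamma_m$ is the rescaling of a fixed, smooth, finite rank near-minimizer for $\cE_R(g_{\lambda/z_m}a_m)$. The $\gamma_\nu$ are given by (c) with $W=V$. We average each $\gamma_\nu$ with its time reverse. The field then changes the energy of the second sum only by
$$
\int\sum_\nu\psi_\nu^2\varrho_{\gamma_\nu}|A|^2\le C\int_{d\ge cR/Z}f^3|A|^2\le CZ^2/R .
$$
By (c) and \eqref{dyad},
\begin{equation}\label{trial}
\Tr\gamma H_A+\beta\|\nabla a\|^2\le\cW+Z^2\Big(\sum_mz_m^2s_m+CR^{-1/10}\Big)+o(Z^2).
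\end{equation}
Since $F(\beta)\ge\cW-CZ^2$, this shows that $S$ is finite. The density bounds in (c) give
$$
\Tr\gamma\le Z+CZ^{3/5},\qquad
D(\varrho_\gamma-\varrho^\TF)\le C\|\varrho_\gamma-\varrho^\TF\|_{6/5}^2\le CZ^{26/15}.
$$

Multiply $\gamma$ by $1-CZ^{-2/5}$ and approximate it by an operator of finite rank. Then bring its trace up to $Z$ by adding orbitals spread over $B(Z^2)\setminus B(Z)$. These changes cost $o(Z^2)$. Recall that
$$
\Tr\gamma(\cD_A^2-\Vn)+D(\varrho_\gamma)=\Tr\gamma H_A+D(\varrho_\gamma-\varrho^\TF)-D(\varrho^\TF).
$$
By Lieb's variational principle \cite{L}, there is a Slater determinant, built from the range of $\gamma$, whose energy is at most the left side. Let $P$ be its one-body projection. Since this energy is negative, \eqref{LT2} gives $\Tr PJ_A\le CZ^{7/3}$. By the Hardy and diamagnetic inequalities, the exchange energy of $P$ is at most $C(Z\Tr P\Pi_A^2)^{1/2}\le CZ^{5/3}$.

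Finally, replace $a$ by its divergence free part and gauge transform $P$ accordingly. This does not increase $\|\nabla a\|$. Part (ii) now follows from \eqref{trial}, by taking $s_m$ close to $2S(\kappa z_m,\lambda/z_m)$ and $R$ large. This completes the proof of Proposition \ref{prop:cl}.

\step{Step 4: Dependence on $\lambda$.}
Let $\lambda_n\to\lambda$, with $\lambda_n$ finite, and with $\kappa\le\kappa_0$ if $\lambda=\infty$. Take $M=1$. Choose $Z_n\to\infty$ so fast that $\Lambda_n=\lambda_nZ_n+1\le Z_n^{1+\delta}$ and that the error in \eqref{main}, written with $\lambda_n$, is at most $Z_n^2/n$. Now \eqref{main} also holds along the sequence $(Z_n,\Lambda_n)$, with the limit $\lambda$. Hence $S(\kappa,\lambda_n)\to S(\kappa,\lambda)$.

For the last assertion we use the collapse mechanism of \cite{FLL}. By \cite{LY} there are a normalized $\psi\in H^1$ and a smooth $a\in\dot H^1$ with $\cD_a\psi=0$ and $|\nabla a|\le C\la x\ra^{-3}$. Suppose that $\kappa$ is so large that
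$$
c:=\la\psi,|x|^{-1}\psi\ra-\kappa^{-1}\|\nabla a\|^2>0 .
$$
For $a_t=ta(t\,\cdot)$, the trial function $t^{3/2}\psi(t\,\cdot)$ gives $\cE_1(a_t)+\kappa^{-1}\|\nabla a_t\|^2\le-ct+C$. Fix a large $t$ and let $\lambda\to\infty$. Then $g_\lambda a_t\to a_t$ uniformly, and eventually $|\nabla g_\lambda a_t|\le Ct^{-1}|x|^{-3}$ for $|x|\ge\frac13$. So \eqref{shell} with $R=1$ gives
$$
\limsup_{\lambda\to\infty}2S(\kappa,\lambda)\le-ct+C .
$$
Since $t$ is arbitrary, the proof of Theorem \ref{thm:main} is complete. \qed

\end{document}
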